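\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\title[A Denjoy theorem for typical piecewise smooth maps]{A Denjoy theorem for typical piecewise smooth interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi_1,\ldots,\phi_n:[0,1]\to(0,1)$ be $C^2$ maps with nowhere vanishing derivative, and let $f=\phi_i$ on $[c_{i-1},c_i)$, where $0=c_0<\cdots<c_n=1$. We prove that, for Lebesgue almost every $(c_1,\ldots,c_{n-1})$, the map $f$ has no wandering interval. No assumption of contraction, expansion, injectivity or orientation is made. Among the parameters for which the ranges of the branches have disjoint closures, almost every one gives an asymptotically periodic map. We also prove that, if the branches are increasing, then $f+\delta\ ({\rm mod}\,1)$ has no wandering interval for almost every $\delta$.
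\end{abstract}

\maketitle

\section{Introduction}

Let $I=[0,1)$. We call $f:I\to\R$ a {\it piecewise smooth map} if there are points $0=c_0<c_1<\cdots<c_n=1$ such that each {\it branch} $f\vert_{[c_{i-1},c_i)}$ extends to a $C^2$ map on $[c_{i-1},c_i]$ with nowhere vanishing derivative.

Suppose that $f(I)\subset I$. The {\it itinerary} of $x$ is the sequence of indices of the intervals $[c_{i-1},c_i)$ visited by its orbit. An open interval $W$ is a {\it homterval} if no iterate $f^k(W)$, $k\ge0$, contains one of the points $c_i$. All its points then have the same itinerary. If this itinerary is eventually periodic, they have finite $\omega$-limit sets. Otherwise the iterates of $W$ are pairwise disjoint, and $W$ is called a {\it wandering interval}. We say that $f$ is {\it asymptotically periodic} if every $\omega$-limit set is a periodic orbit.

Wandering intervals are the obstruction to describing an interval map by its symbolic dynamics. A.~Denjoy \cite{D} excluded them for $C^2$ circle diffeomorphisms, and M.~Martens, W.~de~Melo and S.~van~Strien \cite{MMS}, completing the work of many authors, excluded them for smooth interval maps with non-flat critical points. In the presence of discontinuities no amount of smoothness suffices. Wandering intervals occur for the maps $x\mapsto\lambda x+\delta\ ({\rm mod}\,1)$, $0<\lambda<1$ \cite{BC}, and for affine interval exchanges, with or without flips \cite{L,CG,GLP}. S.~Marmi, P.~Moussa and J.-C.~Yoccoz \cite{MMY} showed that almost every combinatorial type of genus at least two is realized by an affine interval exchange having one.

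Here we show that Denjoy's theorem is nevertheless true for typical parameters. Our first result concerns the family
\begin{equation}\label{fdelta}
f_\delta=f+\delta\ ({\rm mod}\,1),\qquad\delta\in\R.
\end{equation}
In the definitions above, the points at which $f+\delta$ is an integer are added to the points $c_i$.

\begin{theorem}\label{translation}
Let $f:I\to\R$ be a piecewise smooth map with increasing branches. Then, for Lebesgue almost every $\delta\in\R$, the map $f_\delta$ has no wandering interval.
\end{theorem}

The hypothesis on the orientation cannot be dropped. In Section \ref{proofoftranslation} we give a piecewise affine contraction with slopes of both signs such that $f_\delta$ has a wandering interval for all small $\delta$.

A.~Nogueira, B.~Pires and R.~A.~Rosales \cite{NPR2} proved that $f_\delta$ is asymptotically periodic for almost every $\delta$ when $f$ is piecewise affine with constant slope $\lambda\in(-1,1)$. Our example shows that this fails for non-constant slope. Other generic results on piecewise contractions can be found in \cite{NPR1,GN,JL,GP}. Without contraction, the generic results known to us concern special classes: monotone circle maps with a gap or a flat piece \cite{K,B,V}, interval exchanges with flips \cite{N}, and piecewise affine circle homeomorphisms with two breaks \cite{G}. D.~Berry and B.~Mestel \cite{BM} studied the wandering intervals of Lorenz maps of bounded nonlinearity. For general piecewise $C^2$ maps, P.~Brand\~ao, J.~Palis and V.~Pinheiro \cite{BPP} proved finiteness theorems for attractors without excluding wandering intervals.

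Our main result has no hypothesis on the orientation. Following \cite{NPR1,NPR2}, we fix the branches and move the discontinuities. We call $\Phi=\{\phi_1,\ldots,\phi_n\}$, $n\ge2$, a {\it smooth iterated function system} (smooth IFS) if each $\phi_i:[0,1]\to(0,1)$ is a $C^2$ map with nowhere vanishing derivative. Set
$$\Omega_{n-1}=\{c=(c_1,\ldots,c_{n-1}):0<c_1<\cdots<c_{n-1}<1\},\qquad c_0=0,\quad c_n=1.$$
For $c\in\Omega_{n-1}$, define $f_{\Phi,c}:I\to I$ by
\begin{equation}\label{mapf}
f_{\Phi,c}(x)=\phi_i(x)\quad\text{if }x\in[c_{i-1},c_i),\qquad1\le i\le n.
\end{equation}
Every piecewise smooth map with $n$ branches whose range has its closure in $(0,1)$ is of this form, as one sees by extending the branches.

\begin{theorem}\label{main}
Let $\Phi$ be a smooth IFS. There exists a meagre set $Z_\Phi\subset\Omega_{n-1}$ of Lebesgue measure zero such that, for every $c\in\Omega_{n-1}\setminus Z_\Phi$, the map $f_{\Phi,c}$ has no wandering interval. Moreover, if two distinct points have the same itinerary under this map, then the $\omega$-limit set of each of them is a periodic orbit.
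\end{theorem}

Thus, for a typical map, every point that is not attracted to a periodic orbit is determined by its itinerary. The branches may contract in some places and expand in others, and their ranges may overlap. The theorem is false for $C^{1+\alpha}$ branches, $\alpha<1$. To see this, cut the circle of a Denjoy counterexample \cite{H} inside a wandering interval, and let the resulting discontinuity move inside the preceding one.

We say that $f_{\Phi,c}$ is {\it separated} if the compact intervals $\phi_i([c_{i-1},c_i])$ are pairwise disjoint. This is an open condition on $c$. For such maps we obtain the conclusion of \cite{NPR1} with no contraction hypothesis.

\begin{theorem}\label{injective}
Let $\Phi$ be a smooth IFS and $c\in\Omega_{n-1}\setminus Z_\Phi$. If $f_{\Phi,c}$ is separated, then it is asymptotically periodic.
\end{theorem}

An injective piecewise smooth map of $I$ becomes separated when the range of each branch is slightly shrunk. Hence asymptotically periodic maps are dense among injective piecewise $C^r$ maps, for every $2\le r\le\infty$, whatever the orientations of the branches. For flows on surfaces, where this shrinking is not available, see the work of C.~Gutierrez and B.~Pires \cite{GuP}, which assumes a contraction property.

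We do not treat critical points, or derivatives that blow up at the discontinuities. Nor do we describe the statistical behaviour of the orbits that are not attracted to periodic orbits.

The article is organized as follows. In Section \ref{closest} we show that a wandering interval must pass infinitely often very close to a discontinuity, compared with its own length, with none of its earlier iterates in between. The tools used there are classical: the distortion estimate of Denjoy and A.~J.~Schwartz \cite{D,S}, and the pull-back of closest returns (see \cite[Chapter IV]{MS}). In Section \ref{proofofmain} we prove Theorem \ref{main} by moving the discontinuity into that iterate, which leaves the earlier iterates untouched. Theorem \ref{injective} is proved in Section \ref{periodicity}, and Theorem \ref{translation} in Section \ref{proofoftranslation}.

\section{Closest approaches to the discontinuities}\label{closest}

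The results of this section will also be applied to an inverse map, so we allow partially defined maps. Let $D$ be a finite union of pairwise disjoint bounded open intervals. These intervals are the {\it components} of $D$, and their endpoints are called {\it walls}. Let $g:D\to\R$ be a map whose restriction to each component extends to the closure as a $C^2$ map with nowhere vanishing derivative. Let $L$ be a Lipschitz constant for $\log|g'|$ on each component.

An open interval $W$ is a homterval of $g$ if all the intervals $W_k=g^k(W)$, $k\ge0$, are defined and contained in $D$. Its itinerary is the sequence of the components containing them, and $W$ is wandering if this sequence is not eventually periodic. Two homtervals that meet have the same itinerary. The shifts of a sequence that is not eventually periodic are pairwise distinct, so the iterates of a wandering interval are pairwise disjoint. In particular, their lengths are summable.

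\begin{definition}
A wandering interval $W$ is {\it saturated} if it is not properly contained in a homterval and $\overline{W_k}\subset D$ for every $k\ge0$.
\end{definition}

\begin{lemma}\label{saturate}
Let $V$ be a wandering interval and $\epsilon>0$. Then some iterate of $V$ is contained in a saturated wandering interval $W$ with $\sum_{k\ge0}|W_k|\le\epsilon$.
\end{lemma}

\begin{proof}
Let $\widehat V_k$ be the union of all the homtervals containing $g^k(V)$. It is a maximal homterval, and $g(\widehat V_k)\subset\widehat V_{k+1}$. The intervals $\widehat V_k$ have distinct itineraries, so they are pairwise disjoint. Hence each wall is an endpoint of at most two of them, and their lengths are summable. It suffices to take $W=\widehat V_k$ with $k$ large.
\end{proof}

In the rest of this section $W$ is a saturated wandering interval, and
$$K=\exp\Big(2L\sum_{k\ge0}|W_k|\Big).$$
The {\it distortion} of a map $h$ on an interval is the supremum of $|h'(x)|/|h'(y)|$ over that interval.

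Choose one of the two sides of $W$. For $k\ge0$, let $C(k)$ be the largest open interval adjacent to $W$ on that side such that, for every $0\le i\le k$, the set $g^i(C(k))$ lies in the same component as $W_i$. It is nonempty because $\overline{W_i}\subset D$. The intervals $C(k)$ decrease. Moreover,
\begin{equation}\label{shrink}
\lim_{k\to\infty}|C(k)|=0,
\end{equation}
since otherwise $W$ would be properly contained in a homterval.

We say that $k$ is a {\it cut} on the chosen side if $k=0$ or $C(k)\ne C(k-1)$. By (\ref{shrink}), there are infinitely many cuts on each side. If $k$ is a cut, then $g^k(C(k))$ is the whole open interval between $W_k$ and one of the two walls of its component.

\begin{lemma}\label{distortion}
The distortion of $g^k$ on $W$ is at most $K$ for every $k\ge0$. On each side of $W$,
$$\lim_{k\to\infty}\frac{|g^k(C(k))|}{|W_k|}=0.$$
\end{lemma}

\begin{proof}
If $g^i(T)$ lies in one component for each $i<k$, where $T$ is an interval, then the distortion of $g^k$ on $T$ is at most $\exp\big(L\sum_{i<k}|g^i(T)|\big)$. With $T=W$ this gives the first claim.

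Let $k$ be so large that $K|C(k)|\le|W|$, and let $T$ be the convex hull of $W\cup C(k)$. We claim that, for $0\le i\le k$,
\begin{equation}\label{ratio}
\frac{|g^i(C(k))|}{|W_i|}\le K\,\frac{|C(k)|}{|W|}\le1.
\end{equation}
This is clear for $i=0$. If it holds for all $l<i$, then $|g^l(T)|\le2|W_l|$ for $l<i$. Hence the distortion of $g^i$ on $T$ is at most $K$, which gives (\ref{ratio}) for $i$. The second claim follows from (\ref{ratio}) and (\ref{shrink}).
\end{proof}

\begin{definition}
Let $a$ be an endpoint of the component containing $W_k$. We say that $k$ is a {\it closest approach} to $a$ if the open interval between $W_k$ and $a$ meets no $W_i$ with $i<k$.
\end{definition}

\begin{proposition}\label{key}
There exist a wall $a$ and closest approaches $m_1<m_2<\cdots$ to $a$ such that
$$\lim_{j\to\infty}\frac{\dist(W_{m_j},a)}{|W_{m_j}|}=0.$$
\end{proposition}

\begin{proof}
By Lemma \ref{distortion}, the distance from $W_k$ to the set of walls tends to zero along the cuts. Thus there are a component and an endpoint $b$ of it such that the iterates of $W$ contained in this component accumulate at $b$. Each of them is at positive distance from $b$. Therefore there are infinitely many closest approaches to $b$.

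Let $k$ be one of them. Choose the side of $W$ for which $g^k(C(k))$ lies between $W_k$ and $b$. Let $m\le k$ be the last cut on this side, so that $C(m)=C(k)$. Then $g^m(C(m))$ is the open interval between $W_m$ and a wall $a$.

We claim that $m$ is a closest approach to $a$. Suppose that $y\in W_i\cap g^m(C(m))$ for some $i<m$. Then
$$g^{k-m}(y)\in W_{i+k-m}\cap g^k(C(k)),\qquad i+k-m<k.$$
This contradicts the fact that $k$ is a closest approach to $b$, and proves the claim.

Since both sides have infinitely many cuts, $m\to\infty$ as $k\to\infty$. By Lemma \ref{distortion},
$$\frac{\dist(W_m,a)}{|W_m|}=\frac{|g^m(C(m))|}{|W_m|}\longrightarrow0.$$
There are finitely many walls, so $a$ is constant along a subsequence.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofofmain}

Throughout this section $\Phi$ is a smooth IFS. For each open interval $U\subset(0,1)$, set
$$E(U)=\{c\in\Omega_{n-1}:U\text{ is a homterval of }f_{\Phi,c}\}.$$

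\begin{lemma}\label{closed}
The set $E(U)$ is closed in $\Omega_{n-1}$.
\end{lemma}

\begin{proof}
Let $c\notin E(U)$, and let $k$ be the first time at which $U_k=f_{\Phi,c}^k(U)$ contains some $c_j$. Let $c'$ be close to $c$. For $i<k$, the interval $U_i$ either contains a coordinate of $c'$ or lies in the domain of the branch with the same index as before. If the first alternative occurs, the least such $i$ shows that $c'\notin E(U)$. Otherwise $f_{\Phi,c'}^k(U)=U_k$ contains $c_j'$, and again $c'\notin E(U)$.
\end{proof}

Let $E$ be a relatively closed subset of an open set of $\R^d$. We say that $E$ is {\it porous at $p\in E$} if there are an index $j$, a constant $A$ and arbitrarily short intervals $H\subset\R$ with the following two properties:
\begin{itemize}
\item[(P1)] $\dist(p_j,H)\le A|H|$;
\item[(P2)] replacing $p_j$ by any point of $H$ gives a point outside $E$.
\end{itemize}
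Such a point $p$ lies in the boundary of $E$, which is nowhere dense. Moreover, $p$ is not a density point of the intersection of $E$ with the line through $p$ in the $j$th direction. By the theorems of Lebesgue and Fubini, the set of points at which $E$ is porous has measure zero.

\begin{proposition}\label{porous}
If $f_{\Phi,c}$ has a wandering interval, then there is an interval $U$ with rational endpoints such that $c\in E(U)$ and $E(U)$ is porous at $c$.
\end{proposition}

\begin{proof}
We apply Section \ref{closest} to the restriction of $f=f_{\Phi,c}$ to $D=\bigcup_i(c_{i-1},c_i)$. By Lemma \ref{saturate}, there is a saturated wandering interval $W$. Choose an open interval $U\subset W$ with rational endpoints and $|U|\ge|W|/2$, and set $U_k=f^k(U)$. Clearly $c\in E(U)$.

Let $a$ and $m_1<m_2<\cdots$ be given by Proposition \ref{key}. The intervals $W_k$, $k\ge1$, lie in the compact subset $\bigcup_i\phi_i([0,1])$ of $(0,1)$. Hence $a=c_j$ for some $1\le j\le n-1$. Let $m$ be a large term of the sequence and let $H=U_m$. By Lemma \ref{distortion} and Proposition \ref{key},
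$$|H|\ge\frac{|W_m|}{2K},\qquad\dist(c_j,H)\le2|W_m|.$$
This gives (P1) with $A=4K$, and $|H|\to0$ as $m\to\infty$.

Let $t\in H$, and let $c'$ be obtained from $c$ by replacing $c_j$ with $t$. Since $t$ lies in a component of $D$ with endpoint $c_j$, we have $c'\in\Omega_{n-1}$. The time $m$ is a closest approach to $c_j$, and $W_m$ is disjoint from the earlier iterates of $W$. Therefore the segment between $c_j$ and $t$ meets none of $W_0,\ldots,W_{m-1}$. The maps $f$ and $f_{\Phi,c'}$ agree outside this segment, so
$$f_{\Phi,c'}^m(U)=U_m\ni t=c_j'.$$
Thus $c'\notin E(U)$, which proves (P2).
\end{proof}

It remains to exclude orbits that converge to a cycle passing through a discontinuity. Let $\mathcal C$ be the countable set of all compositions of one or more maps of $\Phi$. Consider the following conditions on $c\in\Omega_{n-1}$:
\begin{itemize}
\item[(G1)] $h(c_i)\ne c_j$ whenever $h\in\mathcal C$, $0\le i\le n$, $1\le j\le n-1$ and $i\ne j$;
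\item[(G2)] if $h\in\mathcal C$, $1\le j\le n-1$ and $h(c_j)=c_j$, then fixed points of $h$ accumulate at $c_j$ from both sides.
\end{itemize}
Condition (G1) excludes countably many graphs of continuous functions. Condition (G2) excludes countably many values of each coordinate, because only countably many points of a subset of $\R$ are isolated from one side. Hence both conditions hold outside a meagre null set.

\begin{lemma}\label{converge}
Assume that $c$ satisfies {\rm(G2)}, and let $x$ have an eventually periodic itinerary under $f=f_{\Phi,c}$. Then $\omega_f(x)$ is a periodic orbit. If, in addition, the orbit of $x$ is infinite and contains none of the points $c_j$, then $x$ lies in a homterval.
\end{lemma}

\begin{proof}
We may assume that the orbit of $x$ is infinite. Choose $y=f^k(x)$ with a periodic itinerary, and let $p$ be twice its period. Let $h_i\in\mathcal C$ be the composition of the first $p$ branches followed by $f^i(y)$. Being the square of a monotone map, $h_i$ is increasing. Therefore the sequence $f^{i+mp}(y)=h_i^m(f^i(y))$, $m\ge0$, is strictly monotone and converges to a fixed point $z_i\in(0,1)$ of $h_i$.

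There is no fixed point of $h_i$ strictly between $f^i(y)$ and $z_i$. By (G2), $z_i$ is none of the points $c_j$. Hence $f$ is continuous at each $z_i$, and the points $z_i$ form a periodic orbit, which is $\omega_f(x)$.

For large $m$, the open interval between $f^{mp}(y)$ and $z_0$ follows the same $p$ branches as $z_0$ and is mapped into itself by $f^p$. It is thus a homterval, and it contains $f^{(m+1)p}(y)$. If the orbit of $x$ avoids the points $c_j$, then this homterval pulls back to a homterval containing $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z_\Phi$ consist of the parameters at which (G1) or (G2) fails, together with those at which some $E(U)$ is porous, where $U$ has rational endpoints. It is meagre and has measure zero.

Let $c\notin Z_\Phi$. By Proposition \ref{porous}, $f_{\Phi,c}$ has no wandering interval. If two distinct points have the same itinerary, then the open interval between them is a homterval with this itinerary. The itinerary is therefore eventually periodic, and Lemma \ref{converge} applies.
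\end{proof}

\section{Asymptotic periodicity: the separated case}\label{periodicity}

Throughout this section, $c\notin Z_\Phi$ and $f=f_{\Phi,c}$ is separated. In particular $f$ is injective and, by Theorem \ref{main}, all its homtervals have eventually periodic itineraries. Set $I_i=(c_{i-1},c_i)$.

\begin{lemma}\label{ends}
Let $1\le i\le n$ and let $a$ be an endpoint of $I_i$. Then $I_i$ contains a homterval with endpoint $a$.
\end{lemma}

\begin{proof}
Let $v=\phi_i(a)$. Assume first that $f^k(v)$ is one of the points $c_j$, with $k\ge0$ minimal. Then $1\le j\le n-1$ and, by (G1), $f^k(v)=a$. The points of $I_i$ near $a$ all follow the same $k+1$ branches, and the composition $h$ of these branches fixes $a$. By (G2), $h$ has fixed points $z\in I_i$ arbitrarily close to $a$. For such a point $z$ close enough to $a$, the open interval between $a$ and $z$ is a homterval.

Now assume that the orbit of $v$ avoids the points $c_j$. Since $f$ is separated, there is an open interval $G\subset(0,1)$ with endpoint $v$ which is disjoint from $f(I)$. By injectivity, the sets $f^k(G)$ are pairwise disjoint. Hence each $c_j$ lies in the orbit of at most one point of $G$. After shrinking $G$ towards $v$, we may therefore assume that $G$ is a homterval. By continuity, $v$ has the same itinerary as $G$, so its itinerary is eventually periodic.

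We claim that the orbit of $v$ is infinite. Otherwise $v$ is periodic, by injectivity, and so $v=f(y)$ for a point $y$ of its orbit. As $f$ is separated and $v=\phi_i(a)$, this forces $y=a$, contrary to our assumption.

By Lemma \ref{converge}, $v$ lies in a homterval. Its preimage under $\phi_i\vert_{I_i}$ is the required interval.
\end{proof}

Fix a family $\mathcal N$ of $2n$ homtervals given by Lemma \ref{ends}, one at each end of each $I_i$. We will use the following elementary fact twice.

\begin{lemma}\label{reverse}
Let $u$ and $w$ be one-sided sequences. Assume that, for infinitely many $k$, the first $k$ terms of $u$ are the first $k$ terms of $w$ in reverse order. If $w$ is eventually periodic, then $u$ is periodic.
\end{lemma}

\begin{proof}
Suppose that $w$ has period $p$ after its first $q$ terms. Then the first $k-q$ terms of $u$ have period $p$, for arbitrarily large $k$.
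\end{proof}

\begin{proof}[Proof of Theorem \ref{injective}]
By Lemma \ref{converge}, it suffices to show that all itineraries are eventually periodic. Assume by contradiction that the itinerary of $x$ is not. Then the orbit of $x$ enters no member of $\mathcal N$, and it visits each $c_j$ at most once. Replacing $x$ by an iterate, we may assume that it visits none.

Let $B(k)$ be the largest open interval with left endpoint $x$ such that $f^l(B(k))$ lies in the same interval $I_i$ as $f^l(x)$ for every $0\le l\le k$. Since $f$ has no wandering interval, $|B(k)|\to0$. Thus $B(k)\ne B(k-1)$ for infinitely many $k$. For these $k$, the interval $f^k(B(k))$ joins $f^k(x)$ to an endpoint of the interval $I_i$ containing $f^k(x)$, so it contains a member of $\mathcal N$. Fix $N\in\mathcal N$ such that
\begin{equation}\label{cover}
N\subset f^k(B(k))\quad\text{for infinitely many }k.
\end{equation}

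Let $g$ be the inverse of $f$ on $D=\bigcup_i\phi_i(I_i)$, and give the component $\phi_i(I_i)$ the index $i$. By (\ref{cover}), $N$ is a homterval of $g$. Moreover, for infinitely many $k$, the first $k$ terms of its $g$-itinerary are the first $k$ terms of the $f$-itinerary of $x$ in reverse order. By Lemma \ref{reverse}, $N$ is a wandering interval of $g$.

By Lemma \ref{saturate} and Proposition \ref{key}, a subsequence of the intervals $g^m(N)$ shrinks to a wall of $D$. These walls are the images of the endpoints of the intervals $I_i$. Hence there is $N'\in\mathcal N$ such that $g^k(N)\subset N'$ for infinitely many $k$. For these $k$, the first $k$ terms of the $g$-itinerary of $N$ are the first $k$ terms of the $f$-itinerary of $N'$ in reverse order. The latter itinerary is eventually periodic. By Lemma \ref{reverse}, the $g$-itinerary of $N$ is periodic, which is a contradiction.
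\end{proof}

\section{Proof of Theorem \ref{translation}}\label{proofoftranslation}

Let $f:I\to\R$ be a piecewise smooth map with increasing branches, defined by the points $c_0,\ldots,c_n$. Changing $\delta$ moves all the iterates of an interval at once, so closest approaches are of no use here. Instead we use the fact that they all move in the same direction, and that later iterates move faster relative to their lengths. For related density and measure estimates in monotone families of circle maps, see \cite{B,V}.

Regard $f_\delta$ as a map of $\R/\mathbb Z$. For an open interval $U\subset I$, let $F(U)$ be the set of $\delta\in\R$ such that no iterate $f_\delta^k(U)$ contains one of the points $c_i$ $({\rm mod}\,1)$. As in Lemma \ref{closed}, the set $F(U)$ is closed.

\begin{proposition}\label{porous2}
If $f_{\delta_0}$ has a wandering interval, then there is an interval $U$ with rational endpoints such that $\delta_0\in F(U)$ and $F(U)$ is porous at $\delta_0$.
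\end{proposition}

\begin{proof}
Extend each branch of $f$ to a $C^1$ map of $\R$ which is affine on each side of its closed domain. Let $L$ be a Lipschitz constant for the logarithms of the derivatives of these extensions. We apply Section \ref{closest} to $f_{\delta_0}$, taking as walls the points $c_i$ and the points at which $f+\delta_0$ is an integer. By Lemma \ref{saturate}, there is a saturated wandering interval $W$ such that the lengths $s_k=|W_k|$ satisfy
\begin{equation}\label{small}
100L\sum_{k\ge0}s_k\le\log2.
\end{equation}

Let $(l_k,r_k)$ be the interval $(c_{i-1},c_i)$ that contains $W_k$. We claim that
\begin{equation}\label{near}
\dist(W_m,r_m)\le s_m\quad\text{for infinitely many }m.
\end{equation}
Indeed, apply Lemma \ref{distortion} to the right side of $W$. At the cuts $k$, there is a wall to the right of $W_k$, bounding its component, at distance $o(s_k)$. If this wall is $r_k$, take $m=k$. Otherwise $f+\delta_0$ is an integer at this wall, and $W_{k+1}$ is at distance $o(s_{k+1})$ from $1$. Then $r_{k+1}=1$ for large $k$, and we take $m=k+1$.

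Choose $U=(a,b)$ with rational endpoints, $[a,b]\subset W$ and $b-a\ge s_0/2$. Then $\delta_0\in F(U)$. Let $\psi_k:\R\to\R$ be the extended branch of $f+\delta_0$ on $(l_k,r_k)$, minus the integer for which $\psi_k(W_k)=W_{k+1}$. For $x\in[a,b]$ and $t\ge0$, define
$$x_0(t)=x,\qquad x_{k+1}(t)=\psi_k(x_k(t))+t.$$
Set $U_k(t)=(a_k(t),b_k(t))$. If $U_i(t)\subset(l_i,r_i)$ for all $i<k$, then $U_k(t)$ projects onto $f_{\delta_0+t}^k(U)$.

Let $V_i$ be the interval of length $100s_i$ with the same left endpoint as $W_i$. The ratio $s_{i+1}/s_i$ is a value of $\psi_i'$ on $W_i$. Therefore, by (\ref{small}), for any points $y_i\in V_i$,
\begin{equation}\label{product}
\frac{s_k}{2s_l}\le\prod_{i=l}^{k-1}\psi_i'(y_i)\le\frac{2s_k}{s_l},\qquad0\le l\le k.
\end{equation}
Set $S_k=\sum_{l=1}^k1/s_l$. This sequence increases to infinity. Fix $m\ge1$ satisfying (\ref{near}). We claim that, for $0\le k\le m$, $0\le t\le5/S_m$ and $x\in[a,b]$,
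\begin{equation}\label{speed}
x_k(t)\in V_k,\qquad\tfrac12s_kS_k\le\frac{dx_k}{dt}\le2s_kS_k,\qquad|U_k(t)|\ge\frac{s_k}4.
\end{equation}
This is clear for $k=0$. Suppose that it holds for all $i<k$. The second assertion follows from (\ref{product}) and the formula
$$\frac{dx_k}{dt}=\sum_{l=1}^k\prod_{i=l}^{k-1}\psi_i'(x_i(t)).$$
It gives $0\le x_k(t)-x_k(0)\le10s_k$, which implies the first. The third follows from (\ref{product}) with $l=0$.

Let $t_1$ be the least $t\ge0$ such that $b_k(t)=r_k$ for some $k\le m$. By (\ref{near}), we have $r_m-b_m(0)\le2s_m$. Hence, by (\ref{speed}), $t_1\le4/S_m$. Now let
$$t_1<t<t_1+\frac1{8S_m}.$$
For every $k\le m$, the estimates (\ref{speed}) give
$$l_k<a_k(t)<a_k(t_1)+\frac{s_k}4\le b_k(t_1)\le r_k.$$
On the other hand, $b_k(t)>r_k$ for some $1\le k\le m$. For the least such $k$, all the earlier intervals $U_i(t)$ lie in $(l_i,r_i)$, while $r_k\in U_k(t)$. Thus $\delta_0+t\notin F(U)$.

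We have found an interval of length $1/(8S_m)$ in the complement of $F(U)$, at distance at most $4/S_m$ from $\delta_0$. Since $S_m\to\infty$, the set $F(U)$ is porous at $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{translation}]
There are countably many intervals $U$ with rational endpoints, and for each of them the set of points at which $F(U)$ is porous has measure zero. The theorem follows from Proposition \ref{porous2}.
\end{proof}

We close with the example announced in the introduction.

\begin{proposition}
There is a piecewise affine map $f:I\to\R$, with slopes $-\frac12,-\frac12,\frac12,-\frac23$, such that $f_\delta$ has a wandering interval and is not asymptotically periodic for every $|\delta|<\frac1{30}$.
\end{proposition}

\begin{proof}
Choose $\beta\in(\frac56,1)$ such that $R(t)=\frac t6+\beta\ ({\rm mod}\,1)$ has irrational rotation number. All the $\omega$-limit sets of $R$ are then Cantor sets (see \cite{BC}). The interior of $I\setminus R(I)$ has pairwise disjoint iterates, so it contains a homterval of $R$, which must be wandering.

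On $J=[\frac1{10},\frac15)$ set
$$f(x)=\tfrac{13}{20}-\tfrac3{10}R(10x-1),$$
and extend these two affine branches to $[0,\frac14)$. Set $f(y)=\frac y2+\frac58$ on $[\frac14,\frac34)$ and $f(z)=-\frac23z+\frac{11}{15}$ on $[\frac34,1)$. If $x\in J$, $\rho=R(10x-1)$ and $|\delta|<\frac1{30}$, then
\begin{align*}
f_\delta(x)&=\tfrac{13}{20}-\tfrac3{10}\rho+\delta\in(\tfrac14,\tfrac34),\\
f_\delta^2(x)&=\tfrac{19}{20}-\tfrac3{20}\rho+\tfrac32\delta\in(\tfrac34,1),\\
f_\delta^3(x)&=\tfrac1{10}+\tfrac1{10}\rho.
\end{align*}
Hence $f_\delta^3\vert_J$ does not depend on $\delta$ and is affinely conjugate to $R$.
\end{proof}

\end{document}
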